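\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\pp}{\mathbf P^2}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\Db}{\mathrm D^{\mathrm b}}
\newcommand{\sHom}{\mathcal H\mathit{om}}
\newcommand{\glt}{\widetilde{\mathrm{GL}}{}^+(2,\R)}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\newcommand{\Geo}{\Stab^{\mathrm{Geo}}}
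\newcommand{\Alg}{\Stab^{\mathrm{Alg}}}
\newcommand{\Inv}{\Stab^{G}}
\newcommand{\Std}{\Stab^{\dag}}

\title{A Short Proof that the Stability Manifold\\ of the Projective Plane is Contractible}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chunyi Li proved that the principal component of the stability manifold of $\pp$ consists of geometric and algebraic stability conditions, and that it is contractible. We give a short proof which needs neither the classification of stable sheaves nor the computation of walls. Combined with an invariance theorem of Polishchuk, the same proof shows that there is no other component, as Li conjectured.
\end{abstract}

\section*{Introduction}

The stability conditions on the derived category of a smooth projective variety form a complex manifold \cite{Bri07}, whose global shape is known in few cases. On the complex projective plane there are two standard sources of stability conditions. The \emph{geometric} ones are those for which the skyscraper sheaves are stable of a common phase. The \emph{algebraic} ones are built from exceptional triples (Definition \ref{def:alg}). Let $\Std(\pp)$ be the connected component of $\Stab(\pp)$ containing the geometric ones.

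\begin{theorem}[Theorem \ref{thm:main}, Corollary \ref{cor:conn}]
We have
\[\Std(\pp)=\Geo(\pp)\cup\Alg(\pp),\]
and this space is contractible. Moreover, $\Stab(\pp)=\Std(\pp)$.
\end{theorem}

The first sentence is the main theorem of Li \cite{Li17}, and our purpose is to prove it more simply. The second is conjectured in the same paper. To our knowledge it had remained open.

\medskip
\textbf{Rough description of the proof:} We never approach a stability condition from the geometric chamber, so there are no boundaries to analyze. Instead we take any $\sigma$ that is fixed by $\mathrm{PGL}_3$, which is automatic on $\Std(\pp)$, and suppose that a skyscraper sheaf $\cO_x$ is not $\sigma$-stable.
\begin{enumerate}
\item A dimension count, using only Serre duality and multiplication by linear forms, shows that the first or the last stable factor of $\cO_x$ is an exceptional bundle $E$, up to shift (Section \ref{sec:cuts}). By duality we may assume that it is the first.
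\item Then $\sigma$ restricts to $E^\perp$, the derived category of a Kronecker quiver. There it has a stable exceptional pair, and together with $E$ this pair exhibits $\sigma$ as algebraic (Section \ref{sec:restrict}).
\item Lowering the phase of $E$ defines a vector field. Its flow, followed by the dual flow, carries any compact set into the geometric chamber (Section \ref{sec:contr}).
\end{enumerate}
Beyond the foundations of the theory, we quote the description of geometric stability conditions that holds on every surface of Picard rank one, and standard facts on exceptional collections. They are stated in the three review subsections. Polishchuk's theorem enters only in Corollary \ref{cor:conn}.

\medskip
\textbf{Related works:} Li's proof divides the union of the geometric and algebraic parts into cells and shows that this union has no boundary. It relies on the Dr\'ezet--Le Potier classification \cite{DLP}, on the last walls for moduli of sheaves \cite{CHW,LZ}, and on Macr\`i's theorem about the boundary of an algebraic chart \cite[Theorem 4.7]{Mac04}. Fan, Li, Liu and Qiu \cite{FLLQ} give a second contraction, along the global dimension function, starting from Li's decomposition. None of these results is used here.

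Several of our ideas have precedents. Stable factors of skyscraper sheaves, together with invariance under a connected group, are used to determine whole stability manifolds in \cite{FLZ,DV}. The spectral sequence argument of step 1 is in the tradition of Mukai \cite{Muk} and Kuleshov--Orlov \cite{KO}. Its closest relative is Pirozhkov's classification of admissible subcategories of $\Db(\pp)$ \cite{Pir}, which reaches a similar dichotomy for a semiorthogonal decomposition of $\cO_x$. For us semiorthogonality is a conclusion rather than a hypothesis. The resulting triangles are those familiar from the boundary of the geometric chamber \cite{Bri08,BM,Li17}. The lemma on Kronecker quivers in step 2 is Macr\`i's \cite[Lemma 4.2]{Mac07}, and we include a proof. Contracting by a flow that brings the extreme phases of $\cO_x$ together is an idea of Bayer and Bridgeland \cite{BB}.

\medskip
\textbf{Open questions:} Stability manifolds can be disconnected \cite{Nor}. It would be interesting to know whether step 1 has an analogue that proves connectedness for all del Pezzo surfaces.

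\section*{Notations}

We work over $\C$, fix a point $x\in\pp$, and put $G=\mathrm{PGL}_3(\C)$. We usually drop $\pp$ from $\Stab(\pp)$ and its subsets. Serre duality, $\Hom^k(A,B)\cong\Hom^{2-k}(B,A(-3))^*$, is used freely.

\begin{center}
\begin{tabular}{ll}
\hline
$\Hom^k(A,B)$, $\hom(A,B)$ & $\Hom(A,B[k])$, and the dimension of $\Hom(A,B)$\\
$\cH^i(A)$ & the $i$-th cohomology sheaf of $A$\\
$\langle S_1,\dots,S_n\rangle$ & the closure of the $S_i$ under extensions, without shifts\\
$E^\perp$ & the category of all $K$ with $\Hom^\bullet(E,K)=0$\\
$\DD$ & the duality $\mathrm R\sHom(-,\cO)[2]$, which fixes each $\cO_y$\\
$\phi^+(F)$, $\phi^-(F)$ & the extreme Harder--Narasimhan (HN) phases of $F$\\
\hline
\end{tabular}
\end{center}

\section{Geometric stability conditions}

\subsection{Review: Exceptional objects and triples}

A coherent sheaf $F$ on $\pp$ is \emph{rigid} if $\Ext^1(F,F)=0$. Since $G$ is connected, a rigid sheaf is isomorphic to all its translates $g^*F$. Since $G$ acts transitively, it is therefore locally free.

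An object $E$ is \emph{exceptional} if $\Hom^\bullet(E,E)=\C$. A sequence of exceptional objects is an \emph{exceptional collection} if $\Hom^\bullet(E_i,E_j)=0$ for $i>j$. An \emph{exceptional triple} $\cE=(E_1,E_2,E_3)$ is an exceptional collection of sheaves, necessarily bundles, that generates $\Db(\pp)$ and has $\Hom^k(E_i,E_j)=0$ for $k\ne0$.

\begin{theorem}[\cite{GR,KO}]\label{thm:exc}
Every exceptional bundle on $\pp$ is the last member of an exceptional triple. Every exceptional collection of length three in $\Db(\pp)$ becomes an exceptional triple after its members are shifted.
\end{theorem}

For an exceptional triple, $E_3^\perp$ is generated by $E_1$ and $E_2$. By \cite{Bon} it is equivalent to the bounded derived category of the Kronecker quiver with $\hom(E_1,E_2)$ arrows, with $E_1,E_2$ as the indecomposable projectives. Taking minimal projective resolutions, we see that each indecomposable object of $E_3^\perp$ is a shift of the cone of a map $E_1^{\oplus a}\to E_2^{\oplus b}$.

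For an exceptional bundle $E$, define a sheaf $C_E\in E^\perp$ by the evaluation sequence
\begin{equation}\label{eq:CE}
0\to C_E\to E\otimes\Hom(E,\cO_x)\to\cO_x\to0 .
\end{equation}

\begin{lemma}\label{lem:res}
For every exceptional triple there is an exact sequence
\[0\to E_1^{\oplus a}\to E_2^{\oplus b}\to C_{E_3}\to0\qquad\text{with }a,b>0.\]
\end{lemma}

\begin{proof}
Put $C=C_{E_3}$. We have $\Hom^\bullet(E_3,C)=0$ and $\Hom^{\le1}(\cO_x,E_3)=0$, so \eqref{eq:CE} gives $\Hom(C,C)\cong\Ext^1(\cO_x,C)\cong\C$. Thus $C$ is indecomposable. Being a sheaf, it is the kernel of a surjection or the cokernel of an injection $E_1^{\oplus a}\to E_2^{\oplus b}$. It is not locally free, so it is a cokernel, and $a,b>0$.
\end{proof}

\subsection{Review: Geometric stability conditions}

All stability conditions $\sigma=(Z,\cP)$ are assumed to have the support property. We use the following foundations \cite{Bri07,Bri08,BM}. The space $\Stab$ is metrizable, and $\sigma\mapsto Z$ is a local homeomorphism to $\Hom(\mathrm K(\pp),\C)$. For a fixed object, $\phi^\pm$ are continuous in $\sigma$ and stability is an open condition. Each $\cP(\phi)$ is an abelian category of finite length. A stable object has endomorphism ring $\C$, and $\Hom^{\le0}(S,S')=0$ if $S\not\cong S'$ are stable with $\phi(S)\ge\phi(S')$.

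The \emph{dual} $\sigma^*$ of $\sigma$ has slices $\DD\cP(-\phi)$ and central charge $\overline{Z\circ\DD}$. The map $\sigma\mapsto\sigma^*$ is a smooth involution of $\Stab$.

Let $\Geo$ be the set of $\sigma$ for which all skyscraper sheaves are stable of the same phase. For $(s,q)\in\R^2$, let $\sigma_{s,q}$ be the pair formed by the tilt of $\mathrm{Coh}(\pp)$ at slope $s$ and the central charge $(-\ch_2+q\ch_0)+i(\ch_1-s\ch_0)$.

\begin{theorem}[{\cite[Section 10]{Bri08}, \cite[Theorem 3.4, Proposition 3.6]{FLZ}}]\label{thm:geo}
There is an upper semicontinuous function $\Phi\colon\R\to\R$ with $\Phi(s)\le s^2/2$ such that $(s,q,g)\mapsto\sigma_{s,q}\cdot g$ is a homeomorphism
\[\{(s,q): q>\Phi(s)\}\times\glt\longrightarrow\Geo.\]
\end{theorem}

We need no further information about $\Phi$. Increasing $q$ deformation retracts $\{q>\Phi(s)\}$ onto the convex set $\{q\ge s^2/2+1\}$, so $\Geo$ is contractible.

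\begin{lemma}\label{lem:inv}
The set $\Inv$ of stability conditions fixed by $G$ is a union of connected components of $\Stab$, and is preserved by duality. Moreover, $\Geo$ is the open subset of $\Inv$ on which $\cO_x$ is stable.
\end{lemma}

\begin{proof}
Each $g\in G$ acts continuously on the Hausdorff space $\Stab$ and preserves the local homeomorphism $\sigma\mapsto Z$. Hence its fixed locus is open and closed. The action commutes with duality and with $\glt$, and it fixes each $\sigma_{s,q}$. Finally, $G$ permutes the skyscraper sheaves transitively.
\end{proof}

\subsection{Destabilizing triangles}\label{sec:cuts}

\begin{defn}
A \emph{cut} of an object $F$ is an exact triangle $A\to F\to B$ with $\Hom^{\le0}(A,B)=0$. A cut of $\cO_x$ is called \emph{split} if the map of sheaves $\cH^0(A)\to\cO_x$ has a section.
\end{defn}

The dual $\DD B\to\cO_x\to\DD A$ of a cut of $\cO_x$ is again a cut.

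A stability condition provides cuts of any $F\ne0$. Let $F_1$ be the HN factor of largest phase. In $\cP(\phi^+(F))$, choose a stable subobject $S\subset F_1$ and a maximal subobject $A\subset F_1$ lying in $\langle S\rangle$. Then $\Hom(S,F_1/A)=0$. So the cone $B$ of $A\to F$, which lies in $\cP(\le\phi(S))$, satisfies $\Hom^{\le0}(S,B)=0$. We call $A\to F\to B$ an \emph{upper cut}. Dually, the HN factor of smallest phase gives a \emph{lower cut} $A'\to F\to B'$, with $B'\in\langle S'\rangle$ for a stable $S'$ of phase $\phi^-(F)$. The maps from $S$ and $A$ to $F$, and from $F$ to $S'$ and $B'$, are nonzero.

We need two elementary facts about sheaves.

\begin{lemma}\label{lem:sheaves}
Let $F,F'$ be coherent sheaves on $\pp$.
\begin{enumerate}
\item If $\Ext^1(F,F')=0$, then no skyscraper $\cO_y$ embeds in both $F$ and $F'$.
\item If $F'$ contains no skyscraper, then $\hom(F,F'(-1))\le\hom(F,F')$, with equality only if both are zero.
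\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $T\subset F$ and $T'\subset F'$ be the largest subsheaves supported at $y$. The restriction $\Ext^1(F,T')\to\Ext^1(T,T')$ is onto, because $\Ext^2(F/T,T')\cong\Hom(T',F/T)^*=0$. It is also zero: every class in $\Ext^1(F,T')$ comes from a map $F\to F'/T'$, and such a map kills $T$. So $\Ext^1(T,T')=0$. As $\chi(T,T')=0$, we get $\Hom(T,T')=0$, and hence $T=0$ or $T'=0$.

(2) The sheaf $N=\sHom(F,F')$ contains no skyscraper. A general linear form $\ell$ gives an injection $N(-1)\to N$, which proves the inequality. A nonzero section $u$ of $N$ generates a subsheaf $\cO_Y$ with $\dim Y\ge1$, and a general $\ell$ is also a non-zero-divisor on $N/\cO_Y$. If $u=\ell u'$, then $u'$ is therefore a section of $\cO_Y(-1)$, and $\ell$ vanishes nowhere on $Y$. This is impossible, since every line meets $Y$.
\end{proof}

The next proposition is the main point of the paper. No stability condition appears in it.

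\begin{prop}\label{prop:cut}
Let $A\to\cO_x\to B$ be a cut.
\begin{enumerate}
\item If it is split, then its dual is not split.
\item If it is not split and $A\ne0$, then $A$ and $B[-1]$ are sheaves, $A$ contains no skyscraper, and $\Hom^\bullet(A,B)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $C=B[-1]$, $A^i=\cH^i(A)$ and $C^i=\cH^i(C)$. The triangle $C\to A\to\cO_x$ gives isomorphisms $C^i\cong A^i$ for $i\ne0,1$ and an exact sequence
\begin{equation}\label{eq:les}
0\to C^0\to A^0\xrightarrow{\ p\ }\cO_x\to C^1\to A^1\to0 .
\end{equation}
Consider the standard spectral sequence
\[\mathrm E_2^{m,q}=\bigoplus_i\Ext^m(A^i,C^{i+q})\ \Longrightarrow\ \Hom^{m+q}(A,C).\]
It is concentrated in the columns $m=0,1,2$, so its only differentials are $\mathrm E_2^{0,q}\to\mathrm E_2^{2,q-1}$. Since $\Hom^{\le1}(A,C)=0$, we obtain
\begin{equation}\label{eq:ss}
\Ext^1(A^i,C^i)=0\ \text{ for all }i,\qquad
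\mathrm E_2^{0,0}\hookrightarrow\mathrm E_2^{2,-1},\qquad
\mathrm E_2^{0,1}\hookrightarrow\mathrm E_2^{2,0}.
\end{equation}

(1) If $p$ has a section, each $C^i$ is a direct summand of $A^i$. By \eqref{eq:ss} it is rigid, hence locally free. So the cohomology sheaves of $\DD B$ are locally free, and $\cH^0(\DD B)$ does not contain $\cO_x$.

(2) \emph{No $A^i$ contains a skyscraper.} By \eqref{eq:ss} and Lemma \ref{lem:sheaves}(1), it suffices to check that if $\cO_y$ embeds in $A^i$, then it embeds in $C^i$. This is clear if $C^i\to A^i$ is an isomorphism near $y$. Otherwise $y=x$, and there are two cases. If $i=1$, then $\cO_x\subset C^1$ by \eqref{eq:les}. If $i=0$, then every copy of $\cO_x$ in $A^0$ lies in $\ker p=C^0$, because $p$ has no section.

Next we claim that for all $i,j$,
\begin{equation}\label{eq:compare}
\hom(C^i,A^j(-3))\le\hom(A^i,C^j),\quad\text{with equality only if both are zero.}
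\end{equation}
Choose a line $L=\{\ell=0\}$ through $x$ that contains no associated point of $A^j$. This is possible because none of these finitely many points is closed. The composite $A(-1)\xrightarrow{\ell}A\to\cO_x$ vanishes, so $\ell$ lifts to a morphism $A(-1)\to C$, which is an isomorphism away from $L$. Using it twice, we send a map $u\colon C^i\to A^j(-2)$ to the composite
\[A^i(-1)\to C^i\xrightarrow{\ u\ }A^j(-2)\to C^j(-1).\]
If this composite is zero, then the image of $u$ is supported on $L$, so $u=0$. Therefore $\hom(C^i,A^j(-2))\le\hom(A^i,C^j)$, and Lemma \ref{lem:sheaves}(2) gives \eqref{eq:compare}.

Now put
\[h_q=\sum_i\hom(A^i,C^{i+q}),\qquad k_q=\sum_i\hom(C^i,A^{i+q}(-3)).\]
Then $\dim\mathrm E_2^{0,q}=h_q$, and $\dim\mathrm E_2^{2,-q}=k_q$ by Serre duality. Applying \eqref{eq:ss} and \eqref{eq:compare} alternately, we find
\[h_0\le k_1\le h_1\le k_0\le h_0 .\]
The four numbers are equal, so they vanish by the equality case of \eqref{eq:compare}.

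As $h_0=0$, we have $A^i=C^i=0$ whenever $C^i\to A^i$ is an isomorphism. Suppose that $p=0$. Then $A=A^1[-1]$ with $A^1\neq0$, and $0\to\cO_x\to C^1\to A^1\to0$ is exact. If $x$ is in the support of $A^1$, there is a nonzero map $A^1\to\cO_x\subset C^1$. If it is not, the sequence splits. Both contradict $h_0=0$. So $p$ is onto, $A=A^0$ and $C=C^0$. Finally, $k_0=0$ says that $\Ext^2(A,C)=0$, and hence $\Hom^\bullet(A,C)=0$.
\end{proof}

\begin{defn}
For an exceptional bundle $E$, put
\[W_E=\{\sigma\in\Inv:\ E\text{ is $\sigma$-stable and }\phi(E)\ge\phi^+(C_E)+1\}.\]
Let $W$ be the union of all the $W_E$, and let $W^*$ be its image under duality.
\end{defn}

For $\sigma\in W_E$, the sequence \eqref{eq:CE} gives $\phi^+(\cO_x)\le\phi(E)$, and $\Hom(E,\cO_x)\ne0$ gives the reverse inequality. By invariance,
\begin{equation}\label{eq:top}
\phi^+(\cO_y)=\phi(E)\qquad\text{for all }y\in\pp .
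\end{equation}

\begin{prop}\label{prop:nongeo}
We have $\Inv\setminus\Geo=W\cup W^*$.
\end{prop}

\begin{proof}
If $\sigma\in W_E$, then $\cO_x$ is not stable, since it receives a nonzero map from the stable object $E\not\cong\cO_x$ of phase $\phi^+(\cO_x)$. By duality, $\cO_x$ is not stable on $W^*$ either.

Conversely, let $\sigma\in\Inv$ and suppose that $\cO_x$ is not stable. Take an upper cut $A\to\cO_x\to B$ with $A\in\langle S\rangle$, and a lower cut $A'\to\cO_x\to B'$ with $B'\in\langle S'\rangle$. The class of $\cO_x$ is primitive, so $\cO_x\notin\langle S'\rangle$, that is, $A'\ne0$. By the long exact cohomology sequences, the lowest and highest degrees in which $A$ has a nonzero cohomology sheaf are the same as for $S$. The same holds for $B'$ and $S'$.

\emph{If the upper cut is split, then so is the lower cut.} Suppose not. By Proposition \ref{prop:cut}(2), $B'$ and hence $S'$ are concentrated in degree $-1$. As $\cH^0(A)\ne0$, it follows that $S\not\cong S'$, and so $\Hom(A,B')=0$. Then $A\to\cO_x$ factors through $A'$, and the lower cut is split after all.

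The dual of the lower cut is an upper cut for $\sigma^*$. By Proposition \ref{prop:cut}(1), after replacing $\sigma$ by $\sigma^*$ if necessary, we may therefore assume that the upper cut is not split. We show that $\sigma\in W$.

By Proposition \ref{prop:cut}(2), $A$ is a sheaf containing no skyscraper, and $\chi(A,A)=\chi(A,\cO_x)=\rk A$. This number is positive: otherwise $A$ would have one-dimensional support and $\chi(A,A)=-c_1(A)^2<0$. The class of $A$ is a multiple of that of $S$, so $\chi(S,S)>0$. Now $S$ is a subsheaf of $A$ with $\hom(S,S)=1$. Lemma \ref{lem:sheaves}(2) gives $\Hom(S,S(-3))=0$, that is, $\Ext^2(S,S)=0$. Hence $\Ext^1(S,S)=0$.

Thus $E=S$ is an exceptional bundle, and $A$ is a direct sum of copies of $E$. Since $\Hom^\bullet(E,B)=0$, the map $A\to\cO_x$ is the evaluation map of \eqref{eq:CE}. So $C_E[1]\cong B\in\cP(\le\phi(E))$, which means that $\sigma\in W_E$.
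\end{proof}

\section{Algebraic stability conditions}

\subsection{Review: Algebraic stability conditions}

\begin{prop}[{\cite[Section 3]{Mac07}}]\label{prop:chart}
Let $\cE$ be an exceptional triple, let $m_1,m_2,m_3>0$, and suppose that
\begin{equation}\label{eq:ineq}
\phi_1<\phi_2<\phi_3,\qquad\phi_1+1<\phi_3 .
\end{equation}
Exactly one stability condition makes each $E_j$ semistable of phase $\phi_j$ with $|Z(E_j)|=m_j$. The $E_j$ are then stable, and there are a real number $t$ and integers $p_1>p_2>p_3$ with
\[\cP((t,t+1])=\langle E_1[p_1],E_2[p_2],E_3[p_3]\rangle .\]
\end{prop}

\begin{proof}
The intervals $[\phi_1,\phi_2)$ and $[\phi_2,\phi_3)$ have total length greater than $1$, so some coset $t+\Z$ meets both. Define $p_j$ by $\phi_j+p_j\in(t,t+1]$. Then $p_1>p_2>p_3$, so there are no maps of degree $\le0$ between distinct $E_j[p_j]$. The extension closure of a full exceptional collection with this property is the heart of a bounded t-structure. It has finite length, and the members of the collection are its simple objects \cite[Lemmas 3.14, 3.16]{Mac07}. This gives existence and stability. For uniqueness, $\cP((t,t+1])$ must contain this heart, and so equals it.
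\end{proof}

\begin{defn}\label{def:alg}
Let $\Theta_\cE$ be the set of stability conditions in Proposition \ref{prop:chart}. The union of all the $\Theta_\cE$ is denoted by $\Alg$.
\end{defn}

Since stability is an open condition, $\Theta_\cE$ is open, and the $m_j,\phi_j$ are smooth coordinates on it. By uniqueness and the invariance of rigid sheaves, $\Theta_\cE\subset\Inv$. Duality maps $\Theta_\cE$ to the chart of $(E_3^\vee,E_2^\vee,E_1^\vee)$, giving $E_j^\vee$ the phase $-\phi_j-2$. In particular it preserves $\Alg$.

\begin{lemma}[{\cite[Lemma 4.2]{Mac07}}]\label{lem:kron}
Every stability condition on the bounded derived category of a Kronecker quiver has an exceptional pair of stable objects.
\end{lemma}

\begin{proof}
If both simple modules are stable, they form such a pair. Linear duality exchanges them, so we may assume that the simple projective $P$ is not stable. Take an upper cut $A\to P\to B$ with $A\in\langle S\rangle$ and a lower cut $A'\to P\to B'$ with $B'\in\langle S'\rangle$. The category of modules is hereditary, so $S$ and $S'$ are shifts of indecomposable modules.

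We have $\Hom(S,P)\ne0$, and a nonzero map from a module to $P$ splits. As $S\not\cong P$, it follows that $M=S[1]$ is a module. Hence $A[1]$ and $B$ are modules, and $\Hom^{\le1}(A[1],B)=0$ means that $\Hom^\bullet(A,B)=0$. Therefore
\[\Hom^1(A,A)\cong\Hom^1(A,P)=\Ext^2(A[1],P)=0.\]
Similarly, $\Hom(P,S')\ne0$ shows that $S'$ and $B'$ are modules. The nonzero map $P\to B'$ is injective, so $A'[1]$ is a module. Again $\Hom^\bullet(A',B')=0$, and $\Hom^1(B',B')\cong\Hom^1(P,B')=0$.

Thus $\chi(A,A)$ and $\chi(B',B')$ are positive, and so are $\chi(M,M)$ and $\chi(S',S')$. Since $M$ and $S'$ have only scalar endomorphisms, they are exceptional. Finally, $\phi(M)\ge\phi(S'[1])$ and $M\not\cong S'[1]$, so $\Hom^{\le1}(M,S')=0$. Hence $(S',M)$ is an exceptional pair.
\end{proof}

\subsection{Non-geometric stability conditions are algebraic}\label{sec:restrict}

\begin{lemma}\label{lem:van}
Let $\sigma\in W_E$ and $F\in\cP(>\phi(E)-1)$. Then $\Hom^k(E,F)=0$ for $k\ge2$.
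\end{lemma}

\begin{proof}
By \eqref{eq:top}, $\Hom^{<0}(F,\cO_y)=0$ for all $y$, so $\cH^i(F)=0$ for $i>0$. Consequently $\Hom^{<0}(F,-)$ vanishes on sheaves, and $\Hom(F,-)$ is left exact on them. A cubic form vanishing at $x$ embeds $E(-3)$ in $C_E$. Since $\phi^+(C_E)\le\phi(E)-1$, we have $\Hom(F,C_E)=0$. Hence $\Hom^{\le0}(F,E(-3))=0$, and Serre duality gives the claim.
\end{proof}

\begin{prop}\label{prop:union}
We have $\Inv=\Geo\cup\Alg$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:nongeo} and duality, it suffices to show that each $\sigma\in W_E$ is algebraic.

We first check that the HN factors of any $K\in E^\perp$ lie in $E^\perp$. Consider a truncation $K'\to K\to K''$ with $K'\in\cP(>t)$ and $K''\in\cP(\le t)$. After shifting $K$, we may assume that $\phi(E)-1\le t<\phi(E)$. For $k\ge2$ we have $\Hom^k(E,K')=0$ by Lemma \ref{lem:van}. For $k\le1$ we have $\Hom^k(E,K')\cong\Hom^{k-1}(E,K'')=0$, because $t<\phi(E)$. So $K'$ and $K''$ lie in $E^\perp$.

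The slices $\cP(\phi)\cap E^\perp$ therefore define a stability condition on $E^\perp$, which inherits the support property. By Lemma \ref{lem:kron} it has a stable exceptional pair $(E_1,E_2)$. By Theorem \ref{thm:exc} we may shift these objects so that $\cE=(E_1,E_2,E)$ is an exceptional triple. Its members are $\sigma$-semistable. Lemma \ref{lem:res} provides nonzero maps $E_1\to E_2$ and $E_2\to C_E$, so
\[\phi(E_1)<\phi(E_2)\le\phi^+(C_E)\le\phi(E)-1 .\]
Thus \eqref{eq:ineq} holds, and $\sigma\in\Theta_\cE$.
\end{proof}

\subsection{The non-geometric part of an algebraic chart}

\begin{prop}\label{prop:W}
Let $\cE$ be an exceptional triple, and let $\psi$ be the continuous function $\phi^+(C_{E_3})$ on $\Theta_\cE$.
\begin{enumerate}
\item We have $\psi\ge\phi_2$, with equality when $\phi_1\le\phi_2-1$. The function $\psi$ does not depend on the coordinate $\phi_3$.
\item If $W_E$ meets $\Theta_\cE$, then $E\cong E_3$. Hence $W\cap\Theta_\cE=\{\phi_3\ge\psi+1\}$.
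\end{enumerate}
\end{prop}

\begin{proof}
(1) Lemma \ref{lem:res} gives $\phi_2\le\psi\le\max(\phi_2,\phi_1+1)$. It remains to prove independence of $\phi_3$ when $\phi_2<\phi_1+1$. In that case $p_1=p_2+1$ in Proposition \ref{prop:chart}, so up to shift $\langle E_1[1],E_2\rangle$ is a Serre subcategory of $\cP((t,t+1])$. It contains $C_{E_3}$. Thus $\psi$ is the largest value of $\frac1\pi\arg Z\in[\phi_2,\phi_1+1]$ on the nonzero subobjects of $C_{E_3}$ in $\langle E_1[1],E_2\rangle$. This does not involve $\phi_3$.

(2) Let $\sigma\in W_E\cap\Theta_\cE$, and suppose that $F=E_3$ is not isomorphic to $E$. Since $\Hom(F,\cO_x)\neq0$, the sequence \eqref{eq:CE} and Lemma \ref{lem:res} give
\[\phi_3\le\phi^+(\cO_x)\le\max(\phi_3,\phi_2+1,\phi_1+2)<\phi_3+1 .\]
By \eqref{eq:top}, this says that $\phi(E)-1<\phi(F)\le\phi(E)$. Comparing phases, we get $\Hom(E,F)=0$ and $\Hom(F,C_E)=0$. Lemma \ref{lem:van} gives $\Ext^2(E,F)=0$. Also $\Ext^2(F,E)$ is dual to $\Hom(E,F(-3))\subset\Hom(E,F)=0$, so $\Ext^2(F,C_E)=0$ by \eqref{eq:CE}. Writing $r=\rk E$ and $s=\rk F$, we conclude that
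\[\chi(E,F)\le0,\qquad r\chi(F,E)-s=\chi(F,C_E)\le0 .\]
So $\chi(E,F)+\chi(F,E)\le s/r$. But Riemann--Roch and $\chi(E,E)=\chi(F,F)=1$ give
\[\chi(E,F)+\chi(F,E)=rs\Big(\frac{c_1(E)}r-\frac{c_1(F)}s\Big)^2+\frac rs+\frac sr>\frac sr ,\]
a contradiction.
\end{proof}

The open sets $\Geo$ and $\Theta_\cE$ cover $\Inv$, and $W$ meets each of them in a relatively closed set. Hence $W$ and $W^*$ are closed in $\Inv$.

\section{Contractibility}\label{sec:contr}

\subsection{Flowing into the geometric chamber}

\begin{lemma}\label{lem:flow}
Let $N$ be a closed subset of a metrizable smooth manifold $M$, and let $\xi$ be a smooth vector field on $M$. Suppose that the trajectory through each point of $N$ lies in $N$ at all negative times for which it is defined, and lies outside $N$ at some positive time. Then $M\setminus N\hookrightarrow M$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
Multiply $\xi$ by a positive function so that it becomes bounded for a complete Riemannian metric. This only reparametrizes the trajectories, and the flow $\Psi_t$ now exists for all $t$. Put $U=M\setminus N$. By hypothesis $\Psi_t(U)\subset U$ for $t\ge0$, and the increasing open sets $\Psi_t^{-1}(U)$ cover $M$. So every compact set is carried into $U$ in finite time. The flow thus deforms every map $(D^n,\partial D^n)\to(M,U)$, through maps of pairs, to a map into $U$. The inclusion is therefore a weak equivalence, and Whitehead's theorem applies.
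\end{proof}

\begin{prop}\label{prop:he}
Both inclusions $\Geo\subset\Inv\setminus W\subset\Inv$ are homotopy equivalences.
\end{prop}

\begin{proof}
The vector field $\xi_\cE=-\partial/\partial\phi_3$ on $\Theta_\cE$ rotates $Z(E_3)$ at constant angular speed and fixes $Z$ on $E_3^\perp$. So two of these fields agree on the overlap of their charts whenever the two triples have the same last member. Choose a smooth, locally finite partition of unity $\{\rho_0,\rho_\cE\}$ subordinate to the cover $\{\Geo,\Theta_\cE\}$ of $\Inv$, and put
\[\xi=\sum_\cE\rho_\cE\,\xi_\cE .\]
A point of $W$ is not geometric, and by Proposition \ref{prop:W}(2) all charts containing it have the same last member. Hence $\xi=\xi_\cE$ in a neighborhood of $W\cap\Theta_\cE$.

Let $\sigma\in W\cap\Theta_\cE$, and vary $\phi_3$ while fixing the other five coordinates. The resulting curve in $\Theta_\cE$ is parametrized by $\phi_3>\max(\phi_2,\phi_1+1)$. By Proposition \ref{prop:W}, $\psi$ is constant on it, and it meets $W$ in the half-line $\phi_3\ge\psi+1$. The endpoint of this half-line lies in $\Theta_\cE$, because
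\[\psi+1\ge\phi_2+1>\max(\phi_2,\phi_1+1).\]
So the trajectory of $\xi$ through $\sigma$ comes down the half-line from infinity and leaves $W$ at its endpoint. Lemma \ref{lem:flow} shows that $\Inv\setminus W\subset\Inv$ is a homotopy equivalence.

Let $\xi^*$ be the image of $\xi$ under duality. By the dual of the last paragraph, each point of $W^*$ lies on a half-line $\Lambda=\{\phi_1\le c\}\subset W^*$ in some chart, where the other five coordinates are fixed and $c\le\phi_2-1$. The trajectory of $\xi^*$ runs up $\Lambda$ and leaves $W^*$ at its endpoint. On $\Lambda$ we have $\psi=\phi_2$, so a point of $\Lambda$ is in $W$ exactly when $\phi_3\ge\phi_2+1$. This condition does not involve $\phi_1$. Thus $\Lambda$ is either contained in $W$ or disjoint from it.

Lemma \ref{lem:flow} therefore applies to $\xi^*$ on the open set $M=\Inv\setminus W$, with $N=W^*\setminus W$. By Proposition \ref{prop:nongeo}, $M\setminus N=\Geo$.
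\end{proof}

\subsection{Main result}

\begin{theorem}\label{thm:main}
We have $\Std(\pp)=\Geo(\pp)\cup\Alg(\pp)$, and this space is contractible.
\end{theorem}

\begin{proof}
Since $\Geo$ is contractible, so is $\Inv$, by Proposition \ref{prop:he}. By Lemma \ref{lem:inv}, $\Inv$ is a union of connected components and contains $\Geo$. Hence $\Inv=\Std$, and Proposition \ref{prop:union} gives the stated description.
\end{proof}

\begin{cor}\label{cor:conn}
We have $\Stab(\pp)=\Std(\pp)$. In particular, the whole stability manifold of $\pp$ is contractible.
\end{cor}

\begin{proof}
Consider a connected component of the space of numerical stability conditions on a smooth projective variety, and suppose that the linear space of central charges on which it is modeled is defined over $\mathbb Q$. By \cite[Corollary 3.5.2]{Pol}, a connected algebraic group acting on the variety fixes this component pointwise. Under the support property the linear space consists of all central charges, so the hypothesis holds. Thus $\Stab=\Inv=\Std$.
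\end{proof}

\end{document}
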